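\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oM}{\overline{M}}
\newcommand{\oD}{\overline{D}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\setlist{leftmargin=*}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}[equation]{Theorem}
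\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Nef anticanonical bundles and ACyl Calabi-Yau manifolds]{Boundedness of rationally connected varieties with nef anticanonical bundle and of asymptotically cylindrical Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a rationally connected projective variety with klt singularities such that $-\ell K_X$ is a nef Cartier divisor. We prove that $X$ belongs to a bounded family depending only on $\ell$ and $\dim X$. This is the McKernan-Prokhorov conjecture for varieties of bounded Gorenstein index, which was known only up to isomorphism in codimension one. In particular, rationally connected manifolds with nef anticanonical bundle have finitely many deformation types in each dimension. We deduce that for every $n>2$ the simply-connected irreducible asymptotically cylindrical Calabi-Yau $n$-folds lie in finitely many families; Haskins, Hein and Nordstr\"om asked this for $3$-folds with split cross-section. The proof uses neither abundance nor the cone conjecture. In dimensions above five it uses the recently established existence of minimal models.
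\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Background and overview}
Haskins, Hein and Nordstr\"om \cite{HHN} showed that a simply-connected irreducible asymptotically cylindrical (ACyl) Calabi-Yau manifold $M$ of complex dimension $n>2$ is the complement of an anticanonical divisor $\oD$ with torsion normal bundle in a projective orbifold $\oM$. They also proved the converse. The classification of such manifolds thus became a problem about the pairs $(\oM,\oD)$. Hundreds of thousands of families are known for $n=3$ \cite{CHNP}, and the concluding remarks of \cite{HHN} ask whether the total number is finite, at least for $3$-folds with cross-section $\Sph^1\times K3$.

The divisor $-K_{\oM}$ is nef but not big, so $\oM$ lies just outside the range of the boundedness theorems of Koll\'ar-Miyaoka-Mori \cite{KMM} and Birkar \cite{BAB} for Fano varieties. McKernan and Prokhorov \cite{MP} conjectured that boundedness persists in this borderline case: rationally connected $\epsilon$-lc varieties of fixed dimension with nef anticanonical divisor should form a bounded family. For surfaces this is due to Alexeev \cite{Ale}. In higher dimensions the work of Chen-Di Cerbo-Han-Jiang-Svaldi \cite{CDHJS} and Birkar-Di Cerbo-Svaldi \cite{BDS} led to Birkar's theorem \cite[Thm 1.6]{BirSing} that such varieties are bounded \emph{up to isomorphism in codimension one}. This does not bound their topological types, because a variety can have infinitely many small modifications and these can have different cohomology rings.

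This paper has two aims:
\begin{enumerate}
\item to prove actual boundedness when the Gorenstein index is bounded, and in particular for smooth varieties;
\item to deduce that ACyl Calabi-Yau manifolds form finitely many families in every dimension $n>2$, whether or not the cross-section splits.
\end{enumerate}

The established route from boundedness in codimension one to boundedness goes through the Morrison-Kawamata cone conjecture; see \cite{FHS,FX} for elliptic Calabi-Yau varieties and the discussion after \cite[Thm 1.6]{BirSing}. That route is closed here, since both the cone conjecture and abundance fail for manifolds with nef anticanonical bundle (Example \ref{ex:nine}). Instead we bound every ample class at once, in the sense of Theorem \ref{t:decomp}. A numerical criterion for nefness, Theorem \ref{t:nef}, takes over the role of abundance.

\subsection*{Basic terminology}
We work over $\C$ and follow \cite{KM} for the language of birational geometry. A set of projective varieties $X$ of dimension $n$ with reduced divisors $\Sigma$ is \emph{bounded} if there is a number $d$ such that each $X$ has a very ample divisor $H$ with $H^n\leq d$ and $H^{n-1}\cdot\Sigma\leq d$. Its members are then fibres of finitely many projective families. A set of pairs $(X,B)$ is bounded if the $(X,\Supp B)$ are. A \emph{birational contraction} is a birational map whose inverse contracts no divisor.

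\begin{definition}[\cite{BZ}]
A \emph{generalised pair} $(X,B,\bM)$ consists of a normal projective variety $X$, an $\R$-divisor $B\geq0$, and a \emph{nef part} $\bM$. The nef part is given by a nonnegative real combination $M'$ of nef Cartier divisors on some birational model $X'\to X$. Pulling back and pushing forward $M'$ gives a divisor $M_Y$ on every birational model $Y$. We say that $\bM$ \emph{descends} to $Y$ if $M_Y$ and $M'$ have the same pullback to a common resolution. We require the \emph{adjoint divisor} $K_X+B+M_X$ to be $\R$-Cartier. Writing its pullback to $Y\to X$ as $K_Y+B_Y+M_Y$, we define log discrepancies by $a(E)=1-\mathrm{mult}_EB_Y$. The pair is \emph{klt} if all $a(E)>0$, and \emph{$\epsilon$-lc} if all $a(E)\geq\epsilon$.
\end{definition}

\begin{definition}\label{d:class}
$\cC(n,\ell)$ is the set of generalised klt pairs $(X,B,\bM)$ such that $X$ is rationally connected of dimension $n$, $\ell M'$ is Cartier, and $\ell(K_X+B+M_X)\sim0$.
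\end{definition}

For such a pair all log discrepancies lie in $\frac1\ell\Z_{>0}$. If $(X,B)$ is a rationally connected klt pair of dimension $n$ and $-\ell(K_X+B)$ is nef and Cartier, then the nef part $-(K_X+B)$ makes it a member of $\cC(n,\ell)$. On a rationally connected variety numerical and $\R$-linear equivalence of $\R$-Cartier divisors coincide, and we use this without comment.

\subsection*{A boundedness theorem}
Our main result is the following.

\begin{mtheorem}\label{t:main}
Fix positive integers $n$ and $\ell$. The projective klt pairs $(X,B)$ such that $X$ is rationally connected of dimension $n$ and $-\ell(K_X+B)$ is a nef Cartier divisor form a bounded family. In particular, in each dimension there are only finitely many deformation types of rationally connected projective manifolds with nef anticanonical bundle.
\end{mtheorem}

\begin{remark}
We comment on the scope of the theorem and on what it depends on.
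\begin{enumerate}
\item The proofs of Theorems \ref{t:main}--\ref{t:decomp} use the existence of minimal models in the form of Theorem \ref{t:mm}. For $n\leq5$ this is in \cite{HL,LT}. For $n\geq6$ it rests on the 2026 preprint \cite{OAI}, which we use nowhere else.
\item By \cite[Cor 1.8]{BirSing}, rationally connected klt pairs with $K_X+B\sim_\Q0$ have bounded index if the dimension is fixed and the coefficients lie in a fixed DCC set of rationals. Hence these pairs are bounded too.
\item By \cite{CDP}, a simply-connected compact K\"ahler manifold with $\mathrm{Ric}\geq0$ is a product of Ricci-flat factors and rationally connected factors. So those with no Ricci-flat factor have finitely many diffeomorphism types in each dimension.
\end{enumerate}
\end{remark}

\subsection*{Finiteness of ACyl Calabi-Yau manifolds}
Let $M$ be a simply-connected irreducible ACyl Calabi-Yau manifold of dimension $n>2$. By \cite[Thm B]{HHN} its cross-section is $(\Sph^1\times D)/\langle\iota\rangle$, where $D$ is a compact Calabi-Yau manifold and $\iota$ is an automorphism of $D$ of finite order. We call $M$ \emph{split} if $\iota$ is trivial. Let $(\oM,\oD)$ be the compactification of \cite[Thm C]{HHN}.

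\begin{mtheorem}\label{t:acyl}
For each $n>2$ there are finitely many flat projective families $(\mathcal{M},\mathcal{D})\to T$ over smooth connected bases with the following properties.
\begin{enumerate}
\item $\mathcal{M}\setminus\mathcal{D}\to T$ is a smooth morphism and a differentiable fibre bundle.
\item For every simply-connected irreducible {\rm ACyl} Calabi-Yau $n$-fold $M$, the pair $(\oM,\oD)$ is a fibre of one of these families.
\item If $M$ is split, then this family can be taken with $\mathcal{M}$ and $\mathcal{D}$ smooth over $T$.
\end{enumerate}
In particular, such manifolds $M$ have only finitely many diffeomorphism types.
\end{mtheorem}

The split case with $n=3$ answers the question of \cite{HHN}. Part (iii) also shows that in every dimension only finitely many deformation types of compact Calabi-Yau manifolds $D$ occur at the end of a split $M$.

\subsection*{Decomposing ample classes}
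We prove Theorem \ref{t:main} by induction on the dimension, and the induction requires a stronger statement. Call an ample $\R$-divisor $A$ on an $n$-dimensional variety \emph{$d$-decomposable} if
\[
A\equiv a_1N_1+\dots+a_kN_k,\qquad k\leq d,\quad a_j>0,\quad (N_1+\dots+N_k)^n\leq d,
\]
where the $N_j$ are nef Cartier divisors. The sum $\sum N_j$ is then ample.

\begin{mtheorem}\label{t:decomp}
For all $n$ and $\ell$ there is a number $d$ such that if $(X,B,\bM)\in\cC(n,\ell)$, then every ample $\R$-divisor on $X$ is $d$-decomposable.
\end{mtheorem}

\begin{ex}\label{ex:nine}
Let $X$ be the blow-up of $\PP^2$ in nine very general points. Then $-K_X$ is nef but not semiample, and $X$ has infinitely many $(-1)$-curves but no nontrivial automorphisms. Here Theorem \ref{t:decomp} reflects the classical fact that every ample class can be brought into standard form by Cremona transformations. These change the configuration of points, so they act on the family of all such surfaces and not on $X$. See \cite{LSX} for a version of the cone conjecture adapted to such surfaces.
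\end{ex}

To prove Theorem \ref{t:decomp} we move from $A$ in the direction of $K_X$ until we leave the pseudoeffective cone. The exit point defines a Fano type fibration on a birational model, and the induction hypothesis applies to its base. Towers of Fano type fibrations also underlie \cite{CDHJS,BDS,BirSing}. The additional point is to keep track of $A$, which exhibits $X$ itself as the ample model of a divisor in a fixed polytope on a bounded variety.

\subsection*{Testing nefness on bounded subvarieties}
On one variety such a polytope has finitely many ample models, by Shokurov's geography. To make this uniform in a family, in the manner of \cite{HMX,FHS}, we must know that certain divisors which are nef on the generic fibre stay nef over a Zariski open set. Openness of nefness fails for general $\R$-divisors \cite{Les}, and for adjoint divisors on singular varieties it is usually deduced from semiampleness. Our divisors need not be semiample, so we prove the following instead.

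\begin{mtheorem}\label{t:nef}
For all $n,r,d$ there is a number $C$ with the following property. Let $D$ be the adjoint divisor of a generalised klt pair with rational coefficients on an $n$-dimensional variety $Y$, and suppose that $rD$ is Cartier. Let $H$ be a very ample divisor with $H^n\leq d$ and $H-D$ ample. If $D$ is not nef, then there is a subvariety $V\subseteq Y$ with $H^{\dim V}\cdot V\leq C$ such that $D|_V$ is not pseudoeffective.
\end{mtheorem}

Here pseudoeffectivity is tested on the normalisation of $V$. The constant does not depend on the boundary or on the nef part. The proof combines the Angehrn-Siu method of cutting down log canonical centres \cite{AS} with the vanishing argument behind Kawamata's bound on extremal curves \cite{Kaw}.

\subsection*{Concluding remarks}
We do not prove the McKernan-Prokhorov conjecture in full. For varieties with nef anticanonical divisor, Theorem \ref{t:main} shows that what remains is exactly to bound the Gorenstein index in terms of $n$ and $\epsilon$. We need the index in order to realise the nef part on a bounded model (Theorem \ref{t:descent}). For ACyl compactifications we bound it by a separate argument in Section \ref{s:index}.

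Our bounds are not effective. It would be interesting to know how far the list of split ACyl $3$-folds in \cite{CHNP} is from being complete.

\section{Basic properties of generalised pairs}\label{s:basic}

This section collects the results from the literature that we need, together with a version of Shokurov's geography.

\subsection{Removing the nef part}
The following standard lemma will be used repeatedly.

\begin{lemma}\label{l:perturb}
Let $(X,B,\bM)$ be a generalised pair and let $Q$ be nef and big. Then there is a divisor $\Delta\geq B$ with $K_X+\Delta\sim_\R K_X+B+M_X+Q$ such that $(X,\Delta)$ is klt wherever $(X,B,\bM)$ is. If $(X,B,\bM)$ is $\epsilon$-lc and $\epsilon'<\epsilon\leq1$, then we can take $(X,\Delta)$ to be $\epsilon'$-lc. If the data are rational, then we can replace $\sim_\R$ by $\sim_\Q$.
\end{lemma}

\begin{proof}
On a log resolution to which $\bM$ descends, $M'+Q$ is nef and big. So it is $\R$-linearly equivalent to $A_k+\frac1kE$ for all large $k$, with $A_k$ ample and $E\geq0$ fixed. Take $k$ large, represent $A_k$ by a general divisor with small coefficients, and push forward.
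\end{proof}

In particular, the cone and contraction theorems apply to generalised klt pairs. Every negative extremal ray of the adjoint divisor $D$ contains a curve $C$ with $D\cdot C\geq-2n$ \cite[\S3]{HL}.

\subsection{Minimal models}

\begin{theorem}\label{t:mm}
Let $D$ be the adjoint divisor of a $\Q$-factorial generalised klt pair on a rationally connected variety $X$. If $D$ is pseudoeffective, then some $D$-minimal model program terminates with a model on which $D$ is nef.
\end{theorem}

By \cite[Thm 4.1]{HL} it suffices that a minimal model exists. Since $X$ is uniruled, Lazi\'c and Tsakanikas \cite[\S4]{LT} reduce this to the existence of relative minimal models for smooth varieties of dimension $\dim X-1$, which is classical if $\dim X\leq5$. In general it follows from the theorem of \cite{OAI} that every projective log canonical $\Q$-pair with pseudoeffective adjoint divisor has a minimal model. (To pass to the relative case, compactify and add the pullback of a large multiple of an ample divisor on the base.)

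Now let $W$ be a smooth rationally connected projective variety, $\Sigma$ a reduced simple normal crossing (snc) divisor, and $N_1,\dots,N_k$ nef Cartier divisors. Fix a rational $\epsilon\in(0,1)$ and set
\begin{equation}\label{e:polytope}
\begin{gathered}
P=\{p=(\Gamma,\mu): 0\leq\Gamma\leq(1-\epsilon)\Sigma,\ \mu\in[0,2]^k\},\\
D_p=K_W+\Gamma+\textstyle\sum\mu_jN_j.
\end{gathered}
\end{equation}
Each $D_p$ is the adjoint divisor of a generalised klt pair. Let $P^+\subseteq P$ be the compact set where $D_p$ is pseudoeffective. For a birational contraction $\phi:W\dto Y$ to a $\Q$-factorial projective variety, choose a common resolution $\alpha:V\to W$, $\gamma:V\to Y$ and write
\begin{equation}\label{e:zariski}
\alpha^*D_p=\gamma^*\phi_*D_p+F_p.
\end{equation}
Let $P(\phi)$ be the set of $p$ for which $\phi_*D_p$ is nef and $F_p\geq0$. For $p\in P(\phi)$ the negativity lemma shows that the decomposition \eqref{e:zariski} does not depend on $\phi$.

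\begin{lemma}\label{l:geography}
Each $P(\phi)$ is a rational polytope, and $P^+$ is the union of finitely many of them.
\end{lemma}

\begin{proof}
We follow the usual argument; compare \cite{SC} and \cite[\S3]{Bir11}. The condition $F_p\geq0$ defines a rational polytope of generalised klt pairs on $Y$. Within it the nef locus is a rational polytope by Shokurov's polytope theorem, in the form given in \cite[\S3]{HL}.

We show by induction on $\dim Q$ that $Q\cap P^+$ is covered by finitely many $P(\phi)$ for every polytope $Q\subseteq P$. By compactness it suffices to do so near a given $p_0\in Q\cap P^+$. Run a terminating $D_{p_0}$-program $W\dto Y_0$. Shrink $Q$ around $p_0$ so that its steps are $D_q$-negative for all $q\in Q$. By the first paragraph, $D_{p_0}$ is a positive combination of nef Cartier divisors on $Y_0$. So there is $b>0$ such that its degree on any curve is $0$ or at least $b$. This property survives any further $D_{p_0}$-trivial steps, because these Cartier divisors descend along such steps.

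Let $q$ lie in a face of $Q$ not containing $p_0$, and put $q_t=p_0+t(q-p_0)$. Fix $s>0$ with $(1-2s)b>4ns$. For $0<t\leq2s$, a $D_{q_t}$-negative extremal ray is $D_q$-negative, so it contains a curve with $D_q\cdot C\geq-2n$. By the choice of $s$ it is $D_{p_0}$-trivial. Thus if $q_t\in P^+$, a terminating $D_{q_t}$-program from $Y_0$ consists of $D_{p_0}$-trivial, $D_q$-negative steps. On the final model $D_{q_{2s}}$ is nef too, since a negative ray would be $D_{p_0}$-trivial and hence $D_{q_t}$-negative. So the whole segment $I=[p_0,q_{2s}]$ lies in some $P(\phi)$.

The midpoints $q_s$ lie in finitely many polytopes of dimension less than $\dim Q$, so those in $P^+$ are covered by finitely many sets $P(\phi')$. Suppose that $q_s\in P(\phi')$, where $\phi':W\dto Y'$. At $q_s$ the nef term of \eqref{e:zariski} is numerically trivial over $Y'$ and the effective term is exceptional over $Y'$. Both terms are affine along $I$, and they are nef and effective respectively. So the same holds at every point of $I$, which means that $I\subseteq P(\phi')$. The segments $[p_0,q_{2s}]$ fill out a neighbourhood of $p_0$ in $Q$, and the lemma follows.
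\end{proof}

\subsection{Fano type fibrations and descent of nef parts}
A \emph{contraction} is a projective morphism $f:X\to S$ of normal varieties with $f_*\cO_X=\cO_S$. It is of \emph{Fano type} if $-(K_X+\Delta)$ is ample over $S$ for some klt pair $(X,\Delta)$.

\begin{theorem}[Filipazzi-Moraga]\label{t:cbf}
For all $n,\ell$ there is $\ell'$ such that if $(X,B,\bM)\in\cC(n,\ell)$ and $f:X\to S$ is a Fano type contraction, then $S$ underlies a member of $\cC(\dim S,\ell')$.
\end{theorem}

Indeed, \cite[Thm 1.5]{FM} gives $q=q(n,\ell)$ such that the canonical bundle formula can be written as
\[
q(K_X+B+M_X)\sim qf^*(K_S+B_S+M_S),
\]
where $(S,B_S,\bM_S)$ is generalised klt and $q\bM_S$ is given by a nef Cartier divisor. A rational function with vertical divisor is pulled back from $S$, so $\ell q(K_S+B_S+M_S)\sim0$.

\begin{theorem}[{Birkar \cite[Thm 1.3]{BirFT}}]\label{t:ft}
Fix $n,d$ and $\epsilon,\delta>0$. Let $(X,\Delta)$ be a projective $\epsilon$-lc pair of dimension $n$ and let $f:X\to S$ be a contraction with $-K_X$ big over $S$ and $K_X+\Delta\sim_\R f^*L$. Suppose that $S$ has a very ample divisor $H$ with $H^{\dim S}\leq d$ and $H-L$ ample. Let $0\leq\Delta'\leq\Delta$ have nonzero coefficients at least $\delta$. Then the pairs $(X,\Delta')$ are bounded.
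\end{theorem}

\begin{theorem}[{Birkar \cite[Thm 1.5]{BirVol}}]\label{t:descent}
Fix $n,\ell,v$. Let $(X,B,\frac1\ell\sum\bM_j)$ be a generalised klt pair of dimension $n$, where $\ell B$ is integral and each $\bM_j$ is given by a nef Cartier divisor. Suppose that the adjoint divisor is big, of volume at most $v$. Then there are a smooth variety $W$ with a reduced snc divisor $\Sigma$, lying in a bounded family, and a birational map $W\dto X$ with the following properties. The divisor $\Sigma$ contains the exceptional divisors and the strict transform of $B$, and each $\bM_j$ descends to a divisor of bounded degree on $W$.
\end{theorem}

\section{Boundedness}\label{s:bounded}

\subsection{The technical result}
Let $D$ be an $\R$-divisor on a smooth projective variety $W$. Let $W\dto X$ be a birational contraction to a normal projective variety and let $A$ be an ample $\R$-divisor on $X$. We call $(X,A)$ the \emph{ample model} of $D$ if, on a common resolution $\alpha:V\to W$, $\beta:V\to X$, we have
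\[
\alpha^*D\equiv\beta^*A+F\quad\text{with $F$ effective and $\beta$-exceptional}.
\]
In this section we prove Theorems \ref{t:main} and \ref{t:decomp} assuming the next proposition. Its proof occupies Section \ref{s:families}.

\begin{prop}\label{p:uniform}
Fix $n,d$ and a rational $\epsilon\in(0,1)$. Then there is a number $C$ with the following property. Let $W,\Sigma,N_1,\dots,N_k$ be as in \eqref{e:polytope} with $\dim W=n$. Suppose that for some very ample $H$ the numbers $k$, $H^n$, $H^{n-1}\cdot\Sigma$ and $H^{n-1}\cdot N_j$ are at most $d$. If $p\in P$ and $(X,A)$ is the ample model of $D_p$, then $A$ is $C$-decomposable.
\end{prop}

\subsection{Theorem \ref{t:decomp} implies Theorem \ref{t:main}}

\begin{lemma}\label{l:veryample}
There is an integer $c=c(n)$ such that if $(X,B,\bM)\in\cC(n,\ell)$ and $N$ is an ample Cartier divisor on $X$, then $cN$ is very ample.
\end{lemma}

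\begin{proof}
Lemma \ref{l:perturb} gives a klt pair with $K_X+\Delta\sim_\Q\frac12N$. Now apply Koll\'ar's effective base point freeness theorem and the accompanying very ampleness lemma \cite[\S1]{Kol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Regard $(X,B)$ as a member of $\cC(n,\ell)$ and decompose any ample divisor by Theorem \ref{t:decomp}. Then $H=c\sum N_j$ is very ample with $H^n\leq c^nd$. Adjunction on a general curve section gives
\begin{equation}\label{e:degK}
-K_X\cdot H^{n-1}\leq(n-1)H^n+2.
\end{equation}
Since $-K_X-B$ is nef and $\ell B$ is integral, this bounds the degree of $\Supp B$. In the smooth case, stratifying the resulting families gives finitely many smooth families over connected bases.
\end{proof}

\subsection{Proof of Theorem \ref{t:decomp}}
We use induction on $n$, for all $\ell$ at once; the case $n=0$ is trivial. Let $(X,B,\bM)\in\cC(n,\ell)$ and let $A$ be ample. Throughout the proof, ``bounded'' means bounded in terms of $n$ and $\ell$ only.

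\subsection*{Step 1: The fibration attached to $A$}
Let $\pi:\hX\to X$ be a $\Q$-factorial model extracting exactly the exceptional divisors with $a(E)\leq1$ \cite[\S4]{BZ}. The crepant pullback $(\hX,\hB,\bM)$ again lies in $\cC(n,\ell)$. The variety $\hX$ is terminal and uniruled, so $K_{\hX}$ is not pseudoeffective. Since $\pi^*A$ is big, there is a largest $s>0$ such that
\[
D=\pi^*A+sK_{\hX}
\]
is pseudoeffective, and $D$ is not big.

As $\pi^*A$ is nef and big, we can write $\frac1sD\sim_\R K_{\hX}+\Delta$ with $(\hX,\Delta)$ klt and $\Delta$ big. By \cite{BCHM} there are a $D$-minimal model program $\phi:\hX\dto X_1$ and a contraction $f:X_1\to S$ such that
\[
\phi_*D\sim_\R f^*L,\qquad L\text{ ample},\qquad\dim S<n.
\]
Over $S$ we have $-K_{X_1}\equiv\phi_*\Delta$, which is big, so $f$ is of Fano type. Put $B_1=\phi_*\hB$. Since $\ell(K_{\hX}+\hB+M_{\hX})$ is principal, $(X_1,B_1,\bM)$ lies in $\cC(n,\ell)$ and has the same log discrepancies as $(X,B,\bM)$.

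\subsection*{Step 2: Bounding the fibration}
By Theorem \ref{t:cbf} and the induction hypothesis, $L$ is $d'$-decomposable for a bounded $d'$. Write $L\sim_\R\sum l_jL_j$ accordingly. By Lemma \ref{l:veryample}, a bounded multiple $H_S$ of $\sum L_j$ is very ample, and it has bounded degree. If $S$ is a point, there are no $L_j$ and $H_S=0$.

The divisor $B_1+M_{X_1}\sim_\Q-K_{X_1}$ is pseudoeffective and big over $S$. Hence $B_1+M_{X_1}+f^*H_S$ is big, and we write it as $A'+E'$ up to $\Q$-linear equivalence, with $A'$ ample and $E'\geq0$. For small rational $\tau>0$ the generalised pair
\[
\big(X_1,\ (1-\tau)B_1+\tau E',\ (1-\tau)\bM\big)
\]
is $\frac3{4\ell}$-lc. Lemma \ref{l:perturb} with $Q=\tau A'$ gives a $\frac1{2\ell}$-lc pair $(X_1,\Delta_1)$ with $K_{X_1}+\Delta_1\sim_\Q\tau f^*H_S$. For a general $G\in|f^*H_S|$ the pair $(X_1,\Delta_1+\frac12G)$ is still $\frac1{2\ell}$-lc. Theorem \ref{t:ft} now shows that $(X_1,\frac12G)$ is bounded. Thus $X_1$ has a very ample divisor $H_1$ with $H_1^n$ and $H_1^{n-1}\cdot f^*H_S$ bounded.

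\subsection*{Step 3: A bounded smooth model}
Consider the generalised pair on $X_1$ with boundary $B_1$ and nef part $\bM+H_1+\sum f^*L_j$. Its adjoint divisor is $\Q$-linearly equivalent to the ample divisor $H_1+\sum f^*L_j$. This has bounded $H_1$-degree, hence bounded volume by the Khovanskii-Teissier inequality.

Theorem \ref{t:descent} gives a bounded $(W,\Sigma)$ to which $\bM$, $H_1$ and the $f^*L_j$ all descend, with bounded degrees. Since the ample divisor $H_1$ descends, the birational map is a morphism $\rho:W\to X_1$. Set
\[
N_0=\ell M_W,\qquad N_j=\rho^*f^*L_j.
\]
These are nef Cartier divisors. The crepant boundary $B_W$ satisfies $K_W+B_W+M_W\sim_\Q0$, is supported on $\Sigma$, and has coefficients at most $1-\frac1\ell$.

Because $\bM$ descends, an exceptional divisor over $W$ with $a(E)\leq1$ also has log discrepancy at most $1$ for the pair $(W,(1-\frac1\ell)\Sigma)$. Any such divisor is toroidal for $(W,\Sigma)$, with weights summing to at most $\ell$. So a bounded number of blow-ups of strata extracts all of them. We make these blow-ups, add the new divisors to $\Sigma$, and keep the same notation. All the data remain bounded.

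Every prime divisor on $\hX$ has $a(E)\leq1$, so $\psi:W\dto\hX$ is now a birational contraction. The divisors contracted by $\psi$ or by $\phi$ are $\rho$-exceptional on $W$, so they are components of $\Sigma$. The strict transform of $\hB$ is supported on $\Sigma$ as well.

\subsection*{Step 4: Recovering $X$ as an ample model}
Since $\phi$ is a $D$-minimal model program, we have $D\sim_\R\sum l_j\psi_*N_j+E$ with $E\geq0$ and $\phi$-exceptional. Therefore
\begin{equation}\label{e:key}
\pi^*A=D-sK_{\hX}\sim_\R s\hB+E+sM_{\hX}+\sum l_j\psi_*N_j=\psi_*\Xi,
\end{equation}
where
\[
\Xi=\Xi_0+\frac s\ell N_0+\sum_{j\geq1}l_jN_j
\]
and $\Xi_0\geq0$ is supported on $\Sigma$.

Take a common resolution $\alpha:V\to W$, $\beta:V\to\hX$, and put $A_W=\alpha_*\beta^*\pi^*A$. By \eqref{e:key}, $\Xi-A_W$ is $\R$-linearly equivalent to a $\psi$-exceptional divisor. After adding $\psi$-exceptional divisors to $\Xi_0$, we may assume that this divisor is effective.

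Write $B_W=B_W^+-B_W^-$ for the decomposition into positive and negative parts. The divisor $B_W^-$ is $\psi$-exceptional. For $\eta>0$ set
\[
D_\eta=K_W+B_W^++M_W+\eta\,\Xi\ \sim_\R\ \eta A_W+F,
\]
where $F\geq0$ is $\psi$-exceptional. The negativity lemma shows that $\alpha^*A_W-\beta^*\pi^*A$ is effective and $\alpha$-exceptional, hence $\beta$-exceptional. So $(X,\eta A)$ is the ample model of $D_\eta$.

For small $\eta$ the boundary $B_W^++\eta\,\Xi_0$ is at most $(1-\frac1{2\ell})\Sigma$, and the coefficients of the $N_j$ in $D_\eta$ lie in $[0,2]$. Proposition \ref{p:uniform} with $\epsilon=\frac1{2\ell}$ shows that $\eta A$ is $C$-decomposable for a bounded $C$. The same then holds for $A$. \hfill$\Box$

\begin{remark}
The number $\eta$ is not bounded below, so $D_\eta$ can be arbitrarily close to the boundary of the pseudoeffective cone. This is why Proposition \ref{p:uniform} does not follow from the finiteness of models in \cite{BCHM}.
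\end{remark}

\section{Nefness in families}\label{s:families}

\subsection{Proof of Theorem \ref{t:nef}}
By Lemma \ref{l:perturb} and the cone and contraction theorems, there is a contraction $f:Y\to Z$ of an extremal ray $R$ with $D\cdot R<0$. Fix a rational $\delta\in(0,1)$ such that
\begin{equation}\label{e:delta}
(D+\delta H)\cdot R\leq\tfrac12D\cdot R.
\end{equation}
Let $e\geq1$ be the maximal dimension of a fibre of $f$, and let $F$ be an $e$-dimensional irreducible component of a fibre. We have no control over $\delta$ or the degree of $F$, and no bound below will depend on them.

By a \emph{stage} we mean the following data:
\begin{enumerate}
\item a finite morphism $\nu:V\to Y$ from a normal projective variety, and a subvariety $F_V\subseteq V$ with $\nu(F_V)=F$;
\item a $\Q$-divisor $\Delta\geq0$ such that $(V,\Delta)$ is klt at the generic point of $F_V$ and
\[
K_V+\Delta\sim_\Q\nu^*(\lambda D+\mu H),\qquad\lambda\geq1,\quad0\leq\mu<\delta\lambda.
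\]
\end{enumerate}
Write $\deg V=(\nu^*H)^{\dim V}$. Lemma \ref{l:perturb} gives a first stage with $V=Y$ and $\lambda=1$. Put $m=2(n+1)r$.

\medskip\noindent\textbf{Claim.} If $\nu^*D$ is pseudoeffective, then there is another stage $V''$ with $\dim V''<\dim V$, $\lambda''\leq\lambda+m$ and $\deg V''\leq(2\lambda+2m+n+1)^n\deg V$.\medskip

By the Claim, after at most $n$ steps we reach a stage of bounded degree on which $\nu^*D$ is not pseudoeffective. Its image in $Y$ is the required subvariety. It remains to prove the Claim. Since $\nu^*(D+\frac\delta2H)$ is big, it is $\Q$-linearly equivalent to an effective divisor $G$.

\subsection*{Step 1: $(V,\Delta+mG)$ is not klt at the generic point of $F_V$}
Suppose that it is, and let $\cJ$ be its multiplier ideal. For $1\leq j\leq n+1$ consider the Cartier divisor $L=\nu^*(jrD)$. By \eqref{e:delta},
\[
\big((\lambda+m)D+(\mu+\tfrac{m\delta}2)H\big)\cdot R\leq\tfrac{\lambda+m}2D\cdot R<jrD\cdot R.
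\]
So $L-(K_V+\Delta+mG)$ is ample over $Z$, and Nadel vanishing gives $R^e(f\nu)_*(\cJ\otimes\cO(L))=0$.

The fibres of $f\nu$ have dimension at most $e$, so $R^e(f\nu)_*$ is right exact. The cokernel of $\cJ\to\cO_{F_V}$ is supported in dimension less than $e$. It follows that $H^e(F_V,\cO(L))=0$.

Let $\widetilde F\to F_V$ be a resolution and let $Q$ be the pullback of $-rD$ to $\widetilde F$. Then $Q$ is nef and big. The direct image of $\omega_{\widetilde F}$ injects into the dualising sheaf of $F_V$, so duality in top degree yields
\[
H^0(\widetilde F,K_{\widetilde F}+jQ)=0\qquad(1\leq j\leq n+1).
\]
By Kawamata-Viehweg vanishing, $h^0(K_{\widetilde F}+jQ)$ is a polynomial in $j\geq1$ of degree exactly $e\leq n$. It cannot have $n+1$ zeros, so we have a contradiction.

\subsection*{Step 2: A log canonical centre of bounded degree}
Let $c\in(0,m]$ be the log canonical threshold of $G$ with respect to $(V,\Delta)$ at the generic point of $F_V$. Let $V'$ be the minimal log canonical centre of $(V,\Delta+cG)$ containing $F_V$.

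We break ties in the usual way. Take a general $G'\sim_\Q\nu^*H$ vanishing along $V'$. There are arbitrarily small rational $\eta,\eta'>0$ such that, for
\[
\Delta'=\Delta+(1-\eta)cG+\eta'G',
\]
the pair $(V,\Delta')$ is log canonical at the generic point of $F_V$ and $V'$ is its only non-klt centre containing $F_V$. We have $K_V+\Delta'\sim_\Q\nu^*(\lambda'D+\mu'H)$ with $\lambda\leq\lambda'\leq\lambda+m$ and $\mu'<\delta\lambda'$.

Since $H-D$ is ample, so is $2\lambda'H-(\lambda'D+\mu'H)$. The divisor $\nu^*H$ is ample and globally generated. Nadel vanishing and Castelnuovo-Mumford regularity therefore show that $\cJ(V,\Delta')\otimes\cO(k\nu^*H)$ is globally generated for $k=\lceil2\lambda'\rceil+n$. As $V'$ is an irreducible component of the zero locus of this ideal, B\'ezout's theorem gives $\deg V'\leq k^n\deg V$.

\subsection*{Step 3: Subadjunction}
Let $V''$ be the normalisation of $V'$. We use Kawamata's subadjunction in the form of \cite[Thm 1.1]{FH}, which allows $(V,\Delta')$ to be worse than log canonical away from the generic point of $V'$. It says that the pullback of $K_V+\Delta'$ to $V''$ is the adjoint divisor of a generalised pair. Moreover, this pair is klt away from the preimages of the non-lc locus of $(V,\Delta')$ and of the log canonical centres that do not contain $V'$. In particular it is klt over the generic point of $F_V$.

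Choose a subvariety $F_{V''}\subseteq V''$ mapping onto $F_V$, and apply Lemma \ref{l:perturb} with $Q$ a small multiple of the pullback of $H$. This makes $V''$ a stage with $\lambda''=\lambda'$, and proves the Claim and the theorem. \hfill$\Box$

\subsection{Openness of nefness}

\begin{corollary}\label{c:open}
Let $\mathcal{Y}\to T$ be a flat projective family of normal varieties over a variety $T$. Let $D$ be a $\Q$-Cartier $\Q$-divisor on $\mathcal{Y}$ that is nef on the geometric generic fibre. Then there is a dense open set $U\subseteq T$ with the following property. If $t\in U$ and $D|_{Y_t}$ is the adjoint divisor of some generalised klt pair with rational coefficients, then $D|_{Y_t}$ is nef.
\end{corollary}

The pairs on the different fibres need not be related to each other in any way.

\begin{proof}
After shrinking $T$, fix a relatively very ample $H$ with $H-D$ relatively ample, and let $C$ be the constant of Theorem \ref{t:nef}. The subvarieties of degree at most $C$ in the fibres $Y_t$ are the fibres of finitely many flat families of integral varieties $\mathcal{V}_i\to T_i$, where each $T_i$ is irreducible and maps to $T$. Let $U$ be the complement of the closures of the images of those $T_i$ that do not dominate $T$.

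If $T_i$ dominates $T$, then $D+\delta H$ is ample on the generic fibre of $\mathcal{V}_i$ for every rational $\delta>0$. By semicontinuity, a multiple of it has a nonzero section on every fibre. So for $t\in U$ the divisor $D$ is pseudoeffective on every subvariety of $Y_t$ of degree at most $C$. Now apply Theorem \ref{t:nef}.
\end{proof}

\subsection{Proof of Proposition \ref{p:uniform}}
We first add $N_{k+1}=(n+2)H$ to the list of nef divisors. Then $P$ contains a point $p_1$ with $D_{p_1}=K_W+(n+2)H$, which is very ample. Each $K_W+(n+2)H+N_j$ is very ample too, so $N_j$ is linearly equivalent to a difference of effective divisors of bounded degree. Hence all our data occur as fibres of finitely many smooth projective families $\mathcal{W}\to T$, equipped with a relatively snc divisor $\Sigma$ and Cartier divisors $N_j$.

Let $T_0\subseteq T$ be the set of points that correspond to data as in the proposition. We do not know that $T_0$ is constructible. By Noetherian induction we may nevertheless assume that $T$ is irreducible and $T_0$ is dense, and we are free to shrink $T$ or replace it by a generically finite cover. In particular we may assume that the components of $\Sigma$ have irreducible fibres, so that the polytope $P$ is the same for all fibres. We write $D_{p,t}$ for the restriction of $D_p$ to $W_t$.

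\subsection*{Step 1: Spreading out the models}
The geometric generic fibre $W_{\bar\xi}$ is rationally connected. The $N_j$ are nef on it, because they are nef on one closed fibre. Its ground field is abstractly isomorphic to $\C$, so Lemma \ref{l:geography} applies. It gives finitely many birational contractions $\phi_i$ of $W_{\bar\xi}$ whose polytopes $P_i=P(\phi_i)$ have union $P^+$.

After a base change and shrinking, each $\phi_i$ extends to a map $\mathcal{W}\dto\mathcal{Y}_i$ to a flat projective family of normal varieties, and restricts to a birational contraction $W_t\dto Y_{i,t}$ on every fibre. We can also arrange the following for some integer $r$ and all vertices $q$ of $P_i$:
\begin{enumerate}
\item $r\phi_{i*}D_q$ is Cartier on $\mathcal{Y}_i$;
\item the relation \eqref{e:zariski} holds on every fibre, with $F_q$ effective and exceptional.
\end{enumerate}
For $t\in T_0$, property (ii) shows that $\phi_{i*}D_{q,t}$ is the adjoint divisor of a generalised klt pair on $Y_{i,t}$. By Corollary \ref{c:open}, after shrinking $T$ once more, it is nef for all $t\in T_0$, all $i$ and all vertices $q$.

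By convexity, $\phi_{i*}D_{p,t}$ is then nef for all $p\in P_i$ and $t\in T_0$. Intersection numbers are constant in flat families, so
\begin{equation}\label{e:volume}
\vol(D_{p,t})=(\phi_{i*}D_{p,t})^n=\vol(D_{p,\bar\xi})\qquad(p\in P_i,\ t\in T_0).
\end{equation}

\subsection*{Step 2: Identifying the ample model}
Let $t\in T_0$ and let $(X,A)$ be the ample model of $D_{p,t}$. Then $D_{p,t}$ is big. If $p\notin P^+$, the segment from $p_1$ to $p$ leaves $P^+$ at a point $p'$ where $D_{p',\bar\xi}$ is not big. By \eqref{e:volume}, $D_{p',t}$ is not big either. This is impossible, since it is a convex combination of big divisors. So $p\in P_i$ for some $i$.

Put $Y=Y_{i,t}$. By the negativity lemma, $A$ and $\phi_{i*}D_{p,t}$ have numerically equivalent pullbacks to a common resolution. As $A$ is ample, the map $Y\dto X$ is a birational morphism $g$, and
\[
g^*A\equiv\phi_{i*}D_{p,t}=\sum_qa_q\,\phi_{i*}D_{q,t},\qquad a_q>0,
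\]
where $q$ runs over some of the vertices of $P_i$.

Each divisor in this sum is nef, so each is numerically trivial over $X$. Lemma \ref{l:perturb}, applied with $Q$ the pullback of an ample Cartier divisor on $X$, gives a klt pair on $Y$ whose log canonical divisor is numerically trivial over $X$. The relative base point free theorem now shows that $r\phi_{i*}D_{q,t}=g^*N_q'$ for a nef Cartier divisor $N_q'$ on $X$. Thus
\[
A\equiv\sum_q\frac{a_q}rN_q'.
\]
The number of terms and the intersection number $(\sum N_q')^n$ depend only on $i$ and on the chosen set of vertices. There are finitely many such choices, which proves the proposition. \hfill$\Box$

\section{Asymptotically cylindrical Calabi-Yau manifolds}\label{s:acyl}

\subsection{Discussion and overview}
Let $M$ be a simply-connected irreducible ACyl Calabi-Yau manifold of dimension $n>2$. We use the following facts from \cite[Thms B and C, \S3]{HHN}.
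\begin{enumerate}
\item $\mathrm{Hol}(M)=\mathrm{SU}(n)$, and $M=\oM\setminus\oD$ for a projective orbifold $\oM$ with vanishing plurigenera and a divisor $\oD\in|{-K_{\oM}}|$.
\item $\oD=D/G$, where $D$ is a connected Calabi-Yau manifold and $G=\langle\iota\rangle$ is a finite cyclic group that acts faithfully on $D$ and preserves its holomorphic volume form.
\item Near $\oD$ the orbifold $\oM$ is the quotient by $G$ of a neighbourhood of $D$ in a complex manifold. The normal bundle of $D$ is trivial, and $G$ acts on its fibre by a faithful character. If $w$ is a local defining function of $D$, the ACyl metric is uniformly equivalent to $|w|^{-2}|dw|^2+g_D$.
\end{enumerate}
To apply Theorem \ref{t:main} we must check that $\oM$ is rationally connected and bound its Gorenstein index. The second task is vacuous in the split case.

\subsection{Rational connectedness}

\begin{lemma}\label{l:rc}
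$\oM$ is terminal and rationally connected, and $-K_{\oM}$ is nef.
\end{lemma}

\begin{proof}
Let $g\in G$ be nontrivial and fix a point $x\in D$. It acts on $T_xD$ as a nontrivial element of determinant one, and it acts nontrivially in the normal direction. So its age exceeds $1$, and $\oM$ is terminal by the Reid-Tai criterion. The prime divisor $\oD$ is numerically trivial on itself, hence nef.

Let $Z$ be a smooth projective model of the base of the maximal rationally connected fibration of $\oM$, and let $p=\dim Z$. By \cite{GHS}, $Z$ is not uniruled. Zhang's theorem \cite{Zha} states that a non-uniruled rational image of a klt variety with nef anticanonical divisor has Kodaira dimension zero. So $Z$ has a nonzero pluricanonical form.

This form pulls back to a holomorphic section $\sigma$ of $(\Omega^p)^{\otimes k}$ on the smooth locus of $\oM$, and $\sigma$ extends to the orbifold charts by Hartogs' theorem. By (iii), $|\sigma|$ is bounded with respect to the ACyl metric. Since that metric is Ricci-flat K\"ahler, the Bochner formula shows that $\Delta|\sigma|^2$ is a positive multiple of $|\nabla\sigma|^2$. A complete manifold of linear volume growth is parabolic, so $|\sigma|$ is constant and $\sigma$ is parallel.

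At a general point $\sigma$ is a power of a decomposable $p$-form, so it determines a holonomy-invariant $p$-plane in the cotangent space. Hence $p=0$ or $p=n$. The second case would give a nonzero plurigenus of $\oM$, so $p=0$.
\end{proof}

\subsection{The Gorenstein index}\label{s:index}

\begin{lemma}\label{l:index}
There is an integer $\ell=\ell(n)$ such that $\ell K_{\oM}$ is Cartier.
\end{lemma}

\begin{proof}
By Lemma \ref{l:rc} and \cite[Thm 1.6]{BirSing}, $\oM$ is isomorphic in codimension one to a variety $Y$ in a bounded family. The strict transform of $\oD$ is anticanonical on $Y$, so it has bounded degree by \eqref{e:degK}. Thus $\oD$ is birational to a member of a bounded family.

The variety $\oD=D/G$ has canonical singularities and trivial canonical divisor. Its stringy $E$-function can be computed on any smooth projective birational model on which the holomorphic volume form vanishes along an snc divisor. It depends only on the multiplicities of that divisor and the Hodge numbers of its strata \cite{Bat}. Stratifying the bounded family and resolving in families, we see that $E_{\rm st}(\oD;u,v)$ takes only finitely many values.

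On the other hand, Batyrev's form of the McKay correspondence \cite{Bat} gives
\[
E_{\rm st}(\oD;u,v)=\sum_{g\in G}\ \sum_{Z}(uv)^{\mathrm{age}(g,Z)}E(Z;u,v),
\]
where $Z$ runs over the connected components of $D^g/G$. Each $Z$ is projective with quotient singularities, so its cohomology is pure and $E(Z;-1,-1)$ is the sum of its Betti numbers. Hence $E_{\rm st}(\oD;-1,-1)$ is at least the number of elements of $G$ that have a fixed point on $D$. This bounds the orders of all isotropy groups of $\oM$. The Cartier index of $K_{\oM}$ at a point divides the order of the isotropy group, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:acyl}]
By Lemmas \ref{l:rc} and \ref{l:index} and Theorem \ref{t:main}, the varieties $\oM$ are bounded. By \eqref{e:degK}, so are the pairs $(\oM,\oD)$. They therefore occur as fibres of finitely many projective families $(\mathcal{M},\mathcal{D})\to T$.

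We treat the split and non-split cases separately. By Noetherian induction we may assume that $T$ is smooth and connected and that the points corresponding to compactifications are dense in $T$, and we may shrink $T$. We can then assume that the family is flat and that $\mathcal{M}\setminus\mathcal{D}$ is smooth over $T$. In the split case we can assume that $\mathcal{M}$ and $\mathcal{D}$ are smooth over $T$ as well.

Choose a log resolution of $(\mathcal{M},\mathcal{D})$ that is an isomorphism over $\mathcal{M}\setminus\mathcal{D}$. After shrinking $T$, the resolution and all strata of its boundary are smooth over $T$. Ehresmann's theorem for snc pairs now shows that $\mathcal{M}\setminus\mathcal{D}\to T$ is a differentiable fibre bundle.
\end{proof}

\end{document}
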